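\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title{Lagrangian torsion and the Thomas--Yau conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
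Let $X$ be a compact Calabi--Yau manifold. Conjectures of Thomas and of Thomas and Yau predict that a stable almost calibrated Lagrangian in $X$ is Hamiltonian isotopic to a special Lagrangian. We show that they are false. In each complex dimension $n\geq 6$ we find a flat Calabi--Yau torus containing infinitely many embedded Lagrangian tori which no symplectomorphism takes to a minimal submanifold. These tori are stable, have arbitrarily small Lagrangian angle, bound no holomorphic discs, and are smoothly isotopic to a special Lagrangian. The obstruction is the parametrized torsion of the difference between a generating function and its translate by a deck transformation. A simpler construction, which changes the topology of the Lagrangian, gives counterexamples in every dimension $n\geq 3$. Our results do not contradict Joyce's reformulation of the conjectures in terms of the derived Fukaya category.
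\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

Fix a compact Calabi--Yau manifold $X$ of complex dimension $n$. By this we mean a Ricci-flat K\"ahler manifold with a parallel holomorphic volume form $\Omega$, normalized so that $\Omega|_L=e^{i\theta}\vol_L$ on every oriented Lagrangian $L$. Lagrangians are closed and embedded unless we say otherwise. The function $\theta$ is the \emph{Lagrangian angle}. One calls $L$ \emph{special} if $\theta$ is constant and \emph{almost calibrated} if $|\theta|<\pi/2$. The \emph{period} of $L$ is $Z(L)=\int_L\Omega$, and when it is nonzero its argument $\phi(L)$ is the \emph{phase} of $L$.

An almost calibrated $L$ is \emph{unstable} if it is Hamiltonian isotopic to a graded connected sum $K_1\#K_2$ of almost calibrated Lagrangians with $\phi(K_1)\geq\phi(K_2)$, and \emph{stable} otherwise. The sum may be taken at transverse intersection points or along a clean intersection. In any connected sum below, the summands are assumed to have nonzero periods, so that they have phases. We are concerned with the following statements.

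\begin{conjecture}[{\cite[Conjecture 5.2]{Th01}, \cite[Conjecture 7.3]{TY02}}]\label{conj: TY}
Let $L\subset X$ be an almost calibrated Lagrangian.
\begin{enumerate}
\item If $L$ is stable, then it is Hamiltonian isotopic to a special Lagrangian.
\item Suppose that $\vol(L)\leq |Z(K_1)|+|Z(K_2)|$ whenever $L$ is Hamiltonian isotopic to a graded connected sum $K_1\#K_2$. Then the mean curvature flow of $L$ exists for all time and converges to a special Lagrangian in the Hamiltonian isotopy class of $L$.
\end{enumerate}
\end{conjecture}

Lotay and Oliveira \cite{LO24} proved versions of both statements for circle-invariant Lagrangians in Gibbons--Hawking spaces. In the other direction, Wolfson \cite{Wo05} found Lagrangian homology classes in a K3 surface without regular volume minimizers. Neves \cite{Ne13} showed that in a Calabi--Yau surface every Hamiltonian isotopy class contains a Lagrangian whose flow becomes singular, but his initial data are not almost calibrated. Joyce \cite{Jo15} argued that the conjecture is too optimistic. He proposed to replace Hamiltonian isotopy by isomorphism in an enlarged derived Fukaya category, and to allow immersed Lagrangians and surgeries in the flow; see also \cite{Li22}. The recent counterexample to the nearby Lagrangian conjecture \cite{OA26} shows that Hamiltonian isotopy classes are finer than had been expected. It lives in a non-compact cotangent bundle, and its construction does not control the Lagrangian angle. We know of no earlier counterexample to Conjecture \ref{conj: TY} in the almost calibrated form stated above.

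Definitions of stability vary in the literature, so we will verify a property which leaves nothing to test.

\begin{definition}\label{def: indec}
A connected oriented Lagrangian $L$ with $Z(L)>0$ is \emph{indecomposable} if the following hold.
\begin{enumerate}
\item[(a)] If $[L]=[K_1]+[K_2]$ in $H_n(X;\bZ)$ for oriented immersed Lagrangians $K_i$ with nonzero periods, then one of these periods is a negative real number, and $|Z(K_1)|+|Z(K_2)|\geq 3Z(L)$.
\item[(b)] No Lagrangian isotopic to $L$ is a connected sum, at finitely many transverse points, of two Lagrangians with nonzero periods.
\end{enumerate}
\end{definition}

By (a), an indecomposable almost calibrated Lagrangian is stable. By (b), for transverse sums this remains true if no bound is imposed on the angles of the summands. Our main result is the following.

\begin{theorem}\label{thm: main 1}
Let $n\geq 6$ and $0<\ve<1$. There is a flat Calabi--Yau torus $X$ of complex dimension $n$, a special Lagrangian subtorus $L_0$, and embedded Lagrangian tori $L_1,L_2,\ldots\subset X$ with the following properties.
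\begin{enumerate}
\item The Lagrangian angle of each $L_i$ satisfies $|\theta|<\ve$.
\item Each $L_i$ is indecomposable.
\item Each $L_i$ is smoothly isotopic to $L_0$, and $\pi_2(X,L_i)=0$.
\item For $i\geq1$, no symplectomorphism of $X$ takes $L_i$ to a minimal submanifold.
\item No two of $L_0,L_1,L_2,\ldots$ are isotopic through embedded Lagrangians.
\end{enumerate}
\end{theorem}

By item (3) the tori $L_i$ bound no nonconstant holomorphic discs. Hence the conjecture cannot be repaired by requiring Floer homology to be unobstructed, or by requiring $L$ to be smoothly isotopic to a special Lagrangian. If one does not ask for these properties, the dimension can be lowered.

\begin{theorem}\label{thm: main 2}
Let $n\geq3$ and $0<\ve<1$. There is a flat Calabi--Yau torus of complex dimension $n$ containing an indecomposable embedded Lagrangian
$$L\cong T^{n-3}\times\big(T^3\,\#\,(S^1\times S^2)\,\#\,(S^1\times S^2)\big)$$
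with $|\theta|<\ve$, such that every special Lagrangian homologous to $L$ is a flat torus.
\end{theorem}

\begin{corollary}\label{cor: false}
Both parts of Conjecture \ref{conj: TY} are false in every complex dimension $n\geq3$.
\end{corollary}

\begin{remark}
The tori $X$ used for these theorems have irrational K\"ahler class, which is needed only for condition (a). The rest of Theorem \ref{thm: main 1}, including condition (b), also holds on suitable abelian varieties. See Remark \ref{rem: abelian}.
\end{remark}

The idea behind Theorem \ref{thm: main 1} comes from the work of \'Alvarez-Gavela, Igusa and Sullivan \cite{AIS26}. Generating functions can be carried along isotopies, so the parametrized torsion of the bundle which supports a generating function is an isotopy invariant. Nontrivial values are obtained by implanting a bundle of h-cobordisms in a standard model. This cannot be applied to our tori directly, since each of them lifts to a graph in the cover $T^*T^n$ of $X$. We apply it instead to the difference between a generating function of the lift and its translate by a deck transformation. This difference has no critical points, because the torus is embedded in $X$. The bundle of h-cobordisms which we implant lies over a circle, and its torsion is the second obstruction of Hatcher and Wagoner \cite{HW73}. It can be implanted at a place where two sheets of the torus almost touch, by a perturbation which is as small as we like in $C^2$. This is why the torsion is compatible with a small Lagrangian angle.

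The use of pseudo-isotopy invariants to obstruct isotopies of \emph{disjoint} Lagrangians is due to Eliashberg and Gromov \cite{EG98}. Theorem \ref{thm: link} below is a circle-valued form of their argument. The relation between pseudo-isotopies and nonsingular closed one-forms goes back to Laudenbach \cite{La76} and Sikorav \cite{Si82}. For other uses of generating functions to study parametrized torsion see \cite{CP25,Kr18}. Theorem \ref{thm: main 2} does not use torsion. It rests on the standard gluing of Lawlor necks \cite{La89,Jo03}, and the phenomenon it exhibits is of the kind anticipated in \cite{Jo15}.

\subsection{Structure of the article}
In Section \ref{sec: links} we define the torsion of a Lagrangian link in $T^*T^n$ and prove that it is an isotopy invariant. In Section \ref{sec: tori} we construct Lagrangians in flat tori whose lifts form links with nontrivial torsion. In Section \ref{sec: special} we prove the results stated above and discuss the mean curvature flow. Appendix \ref{sec: pseudo} collects what we need from pseudo-isotopy theory.

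\section{Torsion of Lagrangian links}\label{sec: links}

In this section $n\geq6$. We write $T^n=\bR^n/\bZ^n=S^1\times T^{n-1}$, with coordinates $x=(x_1,z)$, and $T^*T^n=T^n\times\bR^n$. We identify $\bR^n$ with the constant one-forms on $T^n$ and with $H^1(T^n;\bR)$. The graph of a one-form $\alpha$ is denoted $\Gamma(\alpha)$. Fix a nonzero constant one-form $b$ with $b(\partial_{x_1})=0$, which we also regard as a linear function of $z\in\bR^{n-1}$. The group $P(N)$, the suspension $S_Q$ and the homomorphism $\Theta$ are recalled in Appendix \ref{sec: pseudo}.

\subsection{The link invariant}

If $K\subset T^*T^n$ is a Lagrangian torus whose projection to $T^n$ is a homotopy equivalence, let $c(K)\in\bR^n$ be the class of $p\,dx|_K$. The translate $K-c(K)$ is exact.

\begin{definition}
A \emph{$b$-link} is a pair $(K,K')$ of disjoint Lagrangian tori as above such that $c(K')-c(K)$ is a positive multiple of $b$. An \emph{isotopy} of $b$-links is a smooth path of $b$-links.
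\end{definition}

A link of graphs $(\Gamma(\alpha),\Gamma(\alpha'))$ is isotopic to $(\Gamma(0),\Gamma(\alpha'-\alpha))$, by subtracting $s\alpha$ from both forms.

\begin{definition}
A \emph{model function} is a function $h$ with compact support in $S^1\times\{|z|<1/2\}$ such that $b+dh$ has no zeros. The associated \emph{model link} is $\Lambda(h)=(\Gamma(0),\Gamma(b+dh))$.
\end{definition}

Choose positively oriented linear coordinates $(y,t)$ on $\bR^{n-1}$ with $t=b(z)$. Then $t+h$ has no critical points, so $h$ defines a class $[h]\in P(S^1\times\bR^{n-2})$. These coordinate systems form a connected set, so the class does not depend on the choice. It is unchanged if $b$ is replaced by a sufficiently close linear function of $z$. It is also unchanged by the scaling
\begin{equation}\label{eq: scale}
h^\lambda(x_1,z)=\lambda\, h(x_1,z/\lambda).
\end{equation}
Hence every class is represented by model functions supported arbitrarily close to $S^1\times 0$.

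\begin{theorem}\label{thm: link}
If the model links $\Lambda(h_0)$ and $\Lambda(h_1)$ are isotopic, then $\Theta[h_0]=\Theta[h_1]$.
\end{theorem}

\begin{definition}
The \emph{torsion} of a $b$-link isotopic to $\Lambda(h)$ is $\tau(K,K')=\Theta[h]\in\bW$.
\end{definition}

Theorem \ref{thm: link} says that the torsion is well-defined. It is the combination of Propositions \ref{prop: lift} and \ref{prop: detect} below.

\subsection{Generating functions}

We use the homotopy lifting property in the following form.

\begin{theorem}[{\cite{Si87}, \cite[Theorem 4.1.1]{EG98}}]\label{thm: hlp}
Let $K_s\subset T^*T^n$, $s\in[0,1]$, be a smooth path of closed embedded exact Lagrangians such that $K_0$ is a graph. There is a nondegenerate quadratic form $Q$ on some $\bR^k$, and a smooth family $F_s:T^n\times\bR^k\to\bR$, such that $F_s-Q$ and its differential are uniformly bounded and
$$K_s=\{(x,\partial_xF_s(x,v)) : \partial_vF_s(x,v)=0\}.$$
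\end{theorem}

\begin{definition}
An \emph{admissible path} is a smooth path of nowhere vanishing one-forms
$$b+d(G_s+\lambda_sQ)\qquad\text{on }T^n\times\bR^k.$$
Here $Q(u)$ is a nondegenerate quadratic form, $\lambda_s>0$, and $G_s$ and $dG_s$ are uniformly bounded. Model functions $h_0,h_1$ are \emph{stably isotopic} if an admissible path joins $b+d(h_0+Q)$ to $b+d(h_1+Q)$ for some $Q$.
\end{definition}

Substituting $u/\sqrt{\lambda_s}$ for $u$, we may always arrange that $\lambda_s=1$ in a stable isotopy. Adding a square, we may arrange that $k\geq1$.

\begin{proposition}\label{prop: lift}
If $\Lambda(h_0)$ and $\Lambda(h_1)$ are isotopic, then $h_0$ and $h_1$ are stably isotopic.
\end{proposition}

\begin{proof}
Let $(K_s,K_s')$ be the isotopy, and write $c(K_s')-c(K_s)=r_sb$, so that $r_s>0$ and $r_0=r_1=1$. Theorem \ref{thm: hlp} gives generating functions $F_s(x,v)$ and $F_s'(x,v')$ for $K_s-c(K_s)$ and $K_s'-c(K_s')$. Put $u=(v,v')$ and $D_s=F_s'-F_s$. Then $D_s$ is a fixed nondegenerate quadratic form $Q(u)$ plus a function which is uniformly bounded together with its differential. A zero of $r_sb+dD_s$ consists of fibrewise critical points of $F_s$ and $F_s'$ over the same $x$ with
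$$\partial_xF_s+c(K_s)=\partial_xF_s'+c(K_s').$$
This would be a point of $K_s\cap K_s'$. Hence $b+d(D_s/r_s)$ is an admissible path.

It remains to correct its ends. For $i\in\{0,1\}$ the function $F_i$ generates the zero section and $F_i'$ generates $\Gamma(dh_i)$. So $E=D_i-h_i$ satisfies $\partial_xE=0$ wherever $\partial_uE=0$. Since $b+dh_i$ has no zeros, neither does $b+dh_i+\lambda\,dE$ for any $\lambda>0$. Write $E=H+Q$, and decrease $\lambda$ from $1$ until
$$\lambda\sup|\partial_xH|<\inf|b+dh_i|.$$
Now scale $H$ to zero. The $x$-component of the form does not vanish during this deformation. Finally, increase $\lambda$ back to $1$. This is an admissible path from $b+dD_i$ to $b+d(h_i+Q)$.
\end{proof}

\subsection{Stable isotopies preserve torsion}

We first show that nothing is lost by closing up the interval of a pseudo-isotopy to a circle.

\begin{lemma}\label{lem: circle}
Suppose that $P(N)$ is abelian. Let $g_s$, $s\in[0,1]$, be a smooth path of functions on $N\times\bR/\bZ$, supported in a fixed compact set, such that $dt+dg_s$ has no zeros. Suppose that $g_0$ and $g_1$ are supported in $N\times(0,1)$. Then $[g_0]=[g_1]$ in $P(N)$.
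\end{lemma}

\begin{proof}
Regard $g_s$ as a periodic function on $N\times\bR$ and put $\varphi_s=t+g_s$. Using a product metric, set
$$V_s=-\dot g_s\,\nabla\varphi_s/|\nabla\varphi_s|^2.$$
This vector field is periodic, with compact support modulo $\bZ$. Its flow $\psi_s$ satisfies $\varphi_s\circ\psi_s=\varphi_0$. Fix an integer $R$ with $|V_s|\leq R-2$. Fix a function $\rho:\bR\to[0,1]$ which is $0$ for $t\leq-1$ and $1$ for $t\geq0$.

For an integer $m>2R$ let $\psi_s^m$ be the flow of $\rho(t)\rho(m-t)V_s$, and put $\varphi^m_s=\varphi_0\circ(\psi^m_s)^{-1}$. These functions have no critical points. They agree with $\varphi_0$ for $t\notin[-1,m+1]$, and with $\varphi_s$ for $t\in[R-1,m-R+1]$. Recall that $\varphi_0$ and $\varphi_1$ are equal to $t$ near all integer levels. We may therefore restrict $\varphi_s^m$ to $N\times[-2,m+2]$ and extend it by $t$. This gives a path of representatives of a single class in $P(N)$. At $s=0$ the class is $(m+4)[g_0]$. At $s=1$ we cut along the levels $t=R$ and $t=m-R$ and obtain
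$$(m+4)[g_0]=A+(m-2R)[g_1]+B,$$
where $A$ and $B$ are the classes of $\varphi_1^m$ on $N\times[-2,R]$ and $N\times[m-R,m+2]$.

The trajectories which determine $A$ do not reach the region $t\geq m$. So $A$ is independent of $m$. By periodicity the same holds for $B$. Subtracting the equations for $m$ and $m+1$ gives the result.
\end{proof}

\begin{proposition}\label{prop: detect}
If $h_0$ and $h_1$ are stably isotopic, then $\Theta[h_0]=\Theta[h_1]$.
\end{proposition}

\begin{proof}
Let $b+d(G_s+Q)$ be a stable isotopy on $T^n\times\bR^k$, with $k\geq1$, $G_0=h_0$ and $G_1=h_1$. Let $C>0$ bound $|G_s|$ and $|dG_s|$.

\emph{Step 1: compact support.} Choose a compactly supported $\chi:\bR^k\to[0,1]$ with $|\nabla\chi|\leq1$ and $\chi=1$ on $\{|\nabla Q|\leq3C\}$. Since $|\partial_u(\chi G_s)|\leq2C$, the forms $b+d(\chi G_s+Q)$ have no zeros. They equal $b+dQ$ outside a compact set, so their norms have a positive lower bound.

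\emph{Step 2: a rational class.} By this lower bound, the path of Step 1 remains nonsingular when $b$ is replaced by a nearby rational form which vanishes on $\partial_{x_1}$. The classes $[h_i]$ are not affected, so we assume that $b$ is rational. A suitable basis of $\bZ^{n-1}$ then gives a linear identification
$$T^n=S^1\times T^{n-2}\times\bR/\ell\bZ,\qquad b=dt,$$
where $\ell>0$ and $t$ is the last coordinate.

\emph{Step 3: small supports at the ends.} For $0<\lambda\leq1$ the function $t+h_i^\lambda(x)\chi(u/\sqrt\lambda)+Q(u)$ is a rescaling of $t+h_i\chi+Q$, where $h_i^\lambda$ is as in \eqref{eq: scale}. So it has no critical points. We extend our path at both ends by letting $\lambda$ decrease, until the perturbations are supported in a very small neighbourhood of $S^1\times\{z=0,u=0\}$.

Now replace the coordinate $t$ by $t+Q(u)$. This is a diffeomorphism of $T^n\times\bR^k$. The path becomes $dt+dg_s$ on $N\times\bR/\ell\bZ$, where $N=S^1\times T^{n-2}\times\bR^k$ and the $g_s$ are supported in a fixed compact set. The two ends are supported in $N\times(-\ell/2,\ell/2)$. By the definition of the suspension they represent $j_*S_Q[h_0]$ and $j_*S_Q[h_1]$. Here $j:S^1\times\bR^{n-2+k}\to N$ is the open embedding given by a small ball in $T^{n-2}$. The group $P(N)$ is abelian because $k\geq1$. After rescaling and translating $t$, Lemma \ref{lem: circle} gives
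$$j_*S_Q[h_0]=j_*S_Q[h_1].$$

\emph{Step 4: $j_*$ is injective.} The torus $T^{n-2}$ is a two-sided hypersurface in $\bR^{n-1}$, so there is an open embedding $T^{n-2}\times\bR^k\to\bR^{n-2+k}$. Its product with the identity of $S^1$ is an open embedding $j':N\to S^1\times\bR^{n-2+k}$. The composite $j'j$ is the product of the identity with a self-embedding of $\bR^{n-2+k}$, which we may take to preserve orientation. It is therefore isotopic to the identity, and $j'_*j_*$ is the identity. Hence $S_Q[h_0]=S_Q[h_1]$, and Theorem \ref{thm: HW} completes the proof.
\end{proof}

\section{Lagrangians in flat tori}\label{sec: tori}

\subsection{The ambient tori}\label{sec: ambient}

Fix integers $n\geq3$ and $0\leq d\leq n-2$. Write $T^n=T^d\times T^{n-d}$, and let $z$ be the coordinate on the second factor. Choose vectors $a_1,\ldots,a_n\in\bR^n$ and a basis $b_1,\ldots,b_n$ of $\bR^n$. The translations
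$$\gamma_j(x,p)=(x+a_j,\,p+b_j)$$
generate a group $\Delta\cong\bZ^n$ which acts freely on $T^*T^n$ and preserves $\omega=\sum dx_k\wedge dp_k$. We put $X=T^*T^n/\Delta$. We abbreviate $a=a_1$, $b=b_1$ and $\gamma=\gamma_1$, and we impose the following conditions.
\begin{enumerate}
\item[(T1)] The first $d$ entries of $b$ are zero.
\item[(T2)] The image of $a$ in $T^{n-d}$ is nonzero.
\item[(T3)] The entries of $b_1,\ldots,b_n$ other than those in (T1), together with the numbers $\langle a_i,b_j\rangle-\langle a_j,b_i\rangle$ for $i<j$, are linearly independent over $\bQ$.
\end{enumerate}
The numbers in (T3) are linearly independent polynomials in the free parameters. So almost every choice which satisfies (T1) also satisfies (T2) and (T3).

For $\kappa>0$, the complex coordinates $x_k+i\kappa p_k$ make $X$ a flat Calabi--Yau manifold, with K\"ahler form $\kappa\omega$ and
$$\Omega=(dx_1+i\kappa\,dp_1)\wedge\cdots\wedge(dx_n+i\kappa\,dp_n).$$
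The symplectic topology of $X$ does not depend on $\kappa$. The zero section projects to an embedded special Lagrangian torus $L_0$ with $Z(L_0)=1$. On the graph of $df$ the form $\Omega$ is $\det(I+i\kappa D^2f)\,dx_1\wedge\cdots\wedge dx_n$, so
\begin{equation}\label{eq: angle}
\theta=\sum_k\arctan(\kappa\lambda_k),\qquad|\theta|\leq n\kappa\|D^2f\|,
\end{equation}
where the $\lambda_k$ are the eigenvalues of the Hessian $D^2f$.

\begin{lemma}\label{lem: classes}
The homology class of every closed oriented immersed Lagrangian in $X$ is an integer multiple of $[L_0]$.
\end{lemma}

\begin{proof}
The group $H_1(X;\bZ)$ has a basis consisting of the standard basis $e_1,\ldots,e_n$ of $H_1(T^n;\bZ)$ and the vectors $(a_j,b_j)$, which we denote by $\gamma_j$. The class $A$ of the Lagrangian lies in $\bigwedge^nH_1(X;\bZ)$, and its contraction with $\omega$ is zero. By (T3), the nonzero values of $\omega$ on pairs of basis vectors are linearly independent over $\bQ$. So the contraction of $A$ with each of the corresponding basic two-forms is zero. This means that no monomial of $A$ contains two basis vectors on which $\omega$ is nonzero.

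A monomial containing $\gamma_j$ with $j\geq2$ can then contain nothing else. A monomial containing $\gamma_1$ can otherwise contain only $e_1,\ldots,e_d$, so it has degree at most $d+1<n$. The only possible monomial of degree $n$ is $e_1\wedge\cdots\wedge e_n=[L_0]$.
\end{proof}

\subsection{Bringing two sheets together}\label{sec: sheets}

We now push a piece of the zero section almost up to its translate $\{p=b\}$. Since $b$ is a basis vector of the lattice spanned by the $b_j$, we can fix $0<\delta<1/2$ such that $0$ and $\pm b$ are the only lattice points within distance $2\delta|b|$ of the segment $[-b,b]$. By (T2) there is a round ball $B\subset T^{n-d}$ about $0$, of radius less than $1/2$, such that $U=T^d\times B$ is disjoint from $U+a$.

Because $\int_0^1dr/r$ diverges, there is a non-increasing function $\sigma:[0,\infty)\to[0,1]$ with $r|\sigma'(r)|\leq\delta$, such that $\sigma(|z|)$ has compact support in $B$ and equals $1$ on a smaller ball $B'$ about $0$. Put $U'=T^d\times B'$ and
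$$f_0(x)=\sigma(|z|)\,b(z).$$
Then $df_0=\sigma\,b+b(z)\sigma'(|z|)\,z/|z|$. Hence $df_0=b$ on $U'$, we have $\langle df_0,b\rangle\leq|b|^2$ everywhere, and all values of $df_0$ lie within $\delta|b|$ of the segment $[0,b]$.

\begin{lemma}\label{lem: double}
Let $\zeta$ be a one-form with compact support in $U'$, not necessarily closed. Let $0<\eta\leq1$ satisfy $\eta|\zeta|\leq\delta|b|$, and put
$$\alpha=(1-\eta)\,df_0-\eta\,\zeta.$$
The double points of the immersion $\Gamma(\alpha)\to X$ correspond bijectively to the zeros of $b+\zeta$. Near each of them the two sheets lift to $\Gamma(\alpha)$ and $\{p=b\}$.
\end{lemma}

\begin{proof}
The values of $\alpha$ lie within $\delta|b|$ of $[0,b]$, so their differences lie within $2\delta|b|$ of $[-b,b]$. By the choice of $\delta$, the only nontrivial elements of $\Delta$ which can identify two points of $\Gamma(\alpha)$ are $\gamma^{\pm1}$. Thus the double points correspond to the points of $\Gamma(\alpha)\cap\gamma\Gamma(\alpha)$, that is, to the solutions of
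$$\alpha(x)=b+\alpha(x-a).$$
If $x\notin U$, this says $\alpha(x-a)=-b$, which is impossible. If $x\in U$, then $\alpha$ vanishes near $x-a$, and the equation says $\alpha(x)=b$. Outside $U'$ we have $\langle b-\alpha,b\rangle\geq\eta|b|^2$, so there is no solution. On $U'$ we have $b-\alpha=\eta(b+\zeta)$.
\end{proof}

\subsection{Tori with nontrivial torsion}

In this subsection $n\geq6$ and $d=1$, so that $b$ is as in Section \ref{sec: links}.

\begin{lemma}\label{lem: formal}
There are model functions $h_1,h_2,\ldots$ supported in $U'$ such that:
\begin{enumerate}
\item the elements $\Theta[h_i]$ are nonzero and distinct;
\item each $dh_i$ can be joined to $0$ by a path of one-forms $\zeta$ with compact support in $U'$, along which $b+\zeta$ has no zeros.
\end{enumerate}
\end{lemma}

\begin{proof}
Send $[h]$ to the homotopy class of $b+dh$ among nowhere vanishing one-forms on $S^1\times\bR^{n-1}$ which equal $b$ outside a compact set. The one-point compactification of $S^1\times\bR^{n-1}$ is homotopy equivalent to $S^n\vee S^{n-1}$. So this is a homomorphism from $P(S^1\times\bR^{n-2})$ to the finitely generated group $\pi_n(S^{n-1})\oplus\pi_{n-1}(S^{n-1})$. Let $P_0$ be its kernel. By Theorem \ref{thm: HW}, the homomorphism $\Theta$ is onto $\bW$, so $\bW/\Theta(P_0)$ is finitely generated. As $\bW$ is not finitely generated, $\Theta(P_0)$ is infinite. Choose classes in $P_0$ with distinct nonzero images. Scale their representatives and the null-homotopies into $U'$ as in \eqref{eq: scale}.
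\end{proof}

For each $i\geq1$ choose $\eta_i\in(0,1)$ so small that $\eta_i\|D^2h_i\|\leq1$, and that $\eta_i|\zeta|\leq\delta|b|$ along the whole path in item (2). Define
$$f_i=(1-\eta_i)f_0-\eta_ih_i,\qquad K_i=\Gamma(df_i),$$
and let $L_i$ be the image of $K_i$ in $X$. We also let $K_0$ be the zero section, which lies over $L_0$, and put $h_0=0$.

\begin{proposition}\label{prop: examples}
For $i\geq0$ the torus $L_i$ is an embedded Lagrangian which is smoothly isotopic to $L_0$, and
$$\tau(K_i,\gamma K_i)=\Theta[h_i].$$
\end{proposition}

\begin{proof}
The case $i=0$ is clear, so let $i\geq1$. Lemma \ref{lem: double} shows that $L_i$ is embedded. It also shows that the torus stays embedded if we first deform $\zeta=dh_i$ to zero as in Lemma \ref{lem: formal} and then increase $\eta$ to $1$. This is a smooth isotopy to $L_0$.

The link $(K_i,\gamma K_i)$ is isotopic to $(\Gamma(0),\Gamma(\beta))$, where
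$$\beta(x)=b-df_i(x)+df_i(x-a).$$
The last two terms are supported in the disjoint sets $U$ and $U+a$. For $0\leq s\leq1$ we have $\langle b+s\,df_i,b\rangle\geq(1-\delta)|b|^2$, so we can scale the last term to zero without creating zeros. Next let $\eta$ increase from $\eta_i$ to $1$ in the closed form
$$b-(1-\eta)\,df_0+\eta\,dh_i.$$
This form equals $\eta(b+dh_i)$ on $U'$, and it pairs positively with $b$ elsewhere. So it has no zeros, and we arrive at the model link $\Lambda(h_i)$.
\end{proof}

\section{Special Lagrangians}\label{sec: special}

\subsection{Stability}

Throughout this section $X$ is one of the tori of Section \ref{sec: ambient}.

\begin{lemma}\label{lem: indec}
Let $L\subset X$ be a connected oriented Lagrangian homologous to $L_0$. Suppose that $\pi_1L$ has nontrivial centre, or is the free product of $\bZ^3$ and a free group. Then $L$ is indecomposable.
\end{lemma}

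\begin{proof}
In the situation of Definition \ref{def: indec}(a), Lemma \ref{lem: classes} shows that the two periods are nonzero integers with sum $1$. So one is negative, and their absolute values add up to at least $3$.

Now suppose that $L$ is diffeomorphic to a connected sum as in Definition \ref{def: indec}(b). Since $n\geq3$, the group $\pi_1L$ is the free product of a free group and the fundamental groups of the components of the two summands. A nontrivial free product has trivial centre, and the Grushko decomposition of a finitely generated group is unique. In either case of the lemma, at most one of the components therefore has a fundamental group which is not free. If a component has free fundamental group, its map to the aspherical manifold $X$ factors up to homotopy through a graph, so it is null-homologous. Hence one of the two summands has period zero.
\end{proof}

\subsection{The counterexamples}

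\begin{proof}[Proof of Theorem \ref{thm: main 1}]
Take $d=1$, and let $L_i$ be the tori of Proposition \ref{prop: examples}. We go through the five properties in order.

(1) We have $\|D^2f_i\|\leq\|D^2f_0\|+1$ for all $i$. By \eqref{eq: angle}, one sufficiently small value of $\kappa$ gives $|\theta|<\ve$ on all the $L_i$.

(2) This is Lemma \ref{lem: indec}, since $\pi_1L_i=\bZ^n$.

(3) The smooth isotopy is part of Proposition \ref{prop: examples}. The relative homotopy group vanishes because $X$ is aspherical and $\pi_1L_i\to\pi_1X$ is injective.

(4) Suppose that a symplectomorphism $\Phi$ takes $L_i$ to a minimal submanifold $M$. The cover $X'$ of $X$ corresponding to $\pi_1M$ is isometric to the product of a flat $n$-torus and $\bR^n$. The manifold $M$ lifts to a closed minimal submanifold $M'\subset X'$. The coordinates of $\bR^n$ restrict to harmonic functions on $M'$, so they are constant. Thus $M'$ is a flat torus of the form $T^n\times\{\mathrm{pt}\}$.

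Lift $\Phi^{-1}$ to a symplectomorphism $\Psi:X'\to T^*T^n$ with $\Psi(M')=K_i$. Then $\Psi^{-1}\gamma\Psi$ is a deck transformation of $X'\to X$, so it is the translation by a vector $w$. Since $\gamma K_i$ is disjoint from $K_i$, the vector $w$ is not tangent to $M'$. Consider the Lagrangians
$$K'(s)=\Psi(M'+sw),\qquad s\geq0.$$
They are disjoint from $K_i$ for $s>0$, and $K'(m)=\gamma^mK_i$ for integers $m\geq0$. The derivative of $c(K'(s))$ is, up to sign, the class of $\omega(w,\cdot)|_{M'}$, which is independent of $s$. Since $c(K'(0))=0$ and $c(K'(1))=b$, we get $c(K'(s))=sb$. Hence $(K_i,\gamma K_i)$ is isotopic to $(K_i,\gamma^mK_i)$ through $b$-links, for every $m\geq1$.

If $m|b|>2\sup|df_i|$, then the two components of the latter link stay disjoint when $f_i$ is scaled to zero. So that link is isotopic to $(\Gamma(0),\Gamma(mb))$, and hence to $\Lambda(0)$. By Theorem \ref{thm: link} and Proposition \ref{prop: examples} we get $\Theta[h_i]=0$, which is false for $i\geq1$.

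(5) An isotopy of embedded Lagrangians from $L_i$ to $L_j$ lifts to a Lagrangian isotopy $K(s)$ from $K_i$ to a translate of $K_j$. Each $K(s)$ embeds in $X$, so it is disjoint from $\gamma K(s)$, and $(K(s),\gamma K(s))$ is a $b$-link. Translations of $T^*T^n$ commute with $\gamma$ and form a connected group. Therefore $(K_i,\gamma K_i)$ is isotopic to $(K_j,\gamma K_j)$. It follows that $\Theta[h_i]=\Theta[h_j]$, so $i=j$.
\end{proof}

\begin{remark}\label{rem: abelian}
Condition (T3) was used only through Lemma \ref{lem: classes}, to verify Definition \ref{def: indec}(a). If we drop it and take the $a_j$ and $b_j$ rational, then $[\omega]$ is rational and $X$ is an abelian variety. The rest of the proof is unchanged.
\end{remark}

\subsection{Lawlor necks}

We recall the following from \cite{La89}; see also \cite{Jo03}. Given $\phi_1,\phi_2,\phi_3\in(0,\pi)$ with sum $\pi$, there is an embedded Lagrangian $S^2\times\bR\subset\bC^3$ on which $\operatorname{Im}\Omega=0$, and which is asymptotic to the planes $\bR^3$ and $\diag(e^{i\phi_1},e^{i\phi_2},e^{i\phi_3})\bR^3$. Each end is the graph of an exact one-form over the complement of a ball in the corresponding plane. The primitive is $O(r^{-1})$, with the corresponding decay of all derivatives.

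\begin{proof}[Proof of Theorem \ref{thm: main 2}]
Take $d=n-3$, so that $B'$ is a three-dimensional ball. By creating a cancelling pair of critical points, we obtain a function $h(z)$ with compact support in $B'$ such that $b(z)+h(z)$ has exactly two critical points, nondegenerate of indices $1$ and $2$. We use the Morse lemma and compose with diffeomorphisms supported near these points. This gives a smooth family $h_\mu$, $\mu\in[2,3]$, such that $b+h_\mu$ has the same two critical points and is quadratic near them, with Hessians $\pm\diag(1,1,-\mu)$.

Choose $0<\eta<1$ with $\eta|dh_\mu|\leq\delta|b|$ for all $\mu$, and put $f=(1-\eta)f_0-\eta h_\mu$. By \eqref{eq: angle} we can choose $\kappa<1/2$ so that $|\theta|<\ve/2$ on $\Gamma(df)$ for all $\mu$. Finally, set
$$\mu=2/(1-\kappa^2\eta^2),\qquad\phi=\arctan(\kappa\eta).$$
Then $\mu\in[2,3]$ and $\arctan(\mu\kappa\eta)=2\phi$.

By Lemma \ref{lem: double}, the image of $\Gamma(df)$ in $X$ has two double loci, each a copy of $T^d$. Near each locus the two sheets are the product of the zero section of $T^*T^d$ with the two planes
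$$\bR^3\qquad\text{and}\qquad\diag(e^{\mp i\phi},e^{\mp i\phi},e^{\pm2i\phi})\,\bR^3$$
in $\bC^3$. Up to complex conjugation, these are the asymptotic planes of the neck with angles $(\phi,\phi,\pi-2\phi)$.

Scale the neck by a small factor. On a fixed annulus in each plane, the primitives describing its ends then tend to zero in $C^\infty$. Cut them off there, take the product with $T^d$, and use the result to replace the two sheets. For a small enough factor we obtain an embedded Lagrangian $L$ on which $\operatorname{Re}\Omega$ has no zeros. We orient $L$ by this form, and then $|\theta|<\ve$. The Lagrangian $L$ is homologous to $L_0$. It is obtained from $T^d\times T^3$ by two surgeries on the factor $T^3$, so it has the stated diffeomorphism type. Its fundamental group is $\bZ^d\times(\bZ^3*\bZ*\bZ)$, so $L$ is indecomposable by Lemma \ref{lem: indec}.

Let $M$ be a special Lagrangian homologous to $L_0$. Its angle is constant and $Z(M)=1$, so
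$$\vol(M)=1=\int_Mdx_1\wedge\cdots\wedge dx_n.$$
The integrand is at most the volume form of $M$, with equality only where the tangent plane is $\{dp=0\}$. Hence $M$ is a union of translates of $L_0$. As its volume is $1$, it is a single translate.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: false}]
Let $L$ be the Lagrangian of Theorem \ref{thm: main 2} or, when $n\geq6$, one of the tori $L_i$ with $i\geq1$. It is almost calibrated and indecomposable, hence stable. Moreover $\vol(L)\leq Z(L)/\cos\ve<3Z(L)$, so by Definition \ref{def: indec}(a) it satisfies the hypothesis of Conjecture \ref{conj: TY}(2). Special Lagrangians are minimal, so in both cases the theorems show that the Hamiltonian isotopy class of $L$ contains none.
\end{proof}

\subsection{The mean curvature flow}

The two families of examples behave differently under the flow. The Lagrangian of Theorem \ref{thm: main 2} is not diffeomorphic to any special Lagrangian in its homology class. Its flow therefore cannot converge smoothly to one, even as a flow of immersions. We do not claim that the Floer homology of this Lagrangian is unobstructed.

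The tori of Theorem \ref{thm: main 1} lift to graphs with small Hessian when $\kappa$ is small. By \cite{CCH12}, their flow through immersions exists for all time and the graphs become flat. Theorem \ref{thm: main 1}(5) then forces the flow in $X$ to pass through self-intersections. Both behaviours are allowed in Joyce's program \cite{Jo15}, which our results leave open. They show that some weakening of Hamiltonian isotopy is necessary, even for unobstructed Lagrangians with arbitrarily small angle.

Our arguments use the fundamental group of $X$ in an essential way, and they do not answer the following.

\begin{question}
Does Conjecture \ref{conj: TY} hold when $X$ is simply connected, or when $n=2$? Does it hold for unobstructed Lagrangians when $3\leq n\leq5$?
\end{question}

\appendix

\section{Functions without critical points}\label{sec: pseudo}

\subsection{The group of pseudo-isotopies}

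Let $N$ be the interior of a compact manifold. Consider the compactly supported functions $h$ on $N\times\bR$ such that $t+h$ has no critical points, where $t$ is the coordinate on $\bR$. We write $P(N)$ for the set of these functions modulo smooth paths with supports in a fixed compact set. Two classes are added by translating representatives in $t$, so that the support of the second lies above that of the first, and taking their sum. By Cerf \cite{Ce70}, the map $g\mapsto t\circ g$ identifies the group of components of the pseudo-isotopy group of $N$ with $P(N)$. In particular $P(N)$ is a group. By clutching, each of its elements determines a bundle of h-cobordisms over the circle.

If $N=N'\times\bR$, the extra direction allows the two supports to be moved past each other, so $P(N)$ is abelian. An open embedding $j$ induces a homomorphism $j_*$ by extension by zero, and isotopic embeddings induce the same homomorphism.

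\subsection{Suspension and the second obstruction}

Let $Q$ be a nondegenerate quadratic form on $\bR^k$, and let $h$ be as above. Choose a compactly supported $\chi:\bR^k\to[0,1]$, equal to $1$ near $0$, with $\sup|h|\cdot|\nabla\chi|<|\nabla Q|$ away from $0$. Then
$$t+h(y,t)\chi(u)+Q(u)$$
has no critical points on $N\times\bR\times\bR^k$. With respect to the new coordinate $t+Q(u)$ it represents a class $S_Q[h]\in P(N\times\bR^k)$. The allowed functions $\chi$ form a convex set, so the class depends only on $[h]$. For $Q=\pm u^2$ these maps are the positive and negative suspensions of pseudo-isotopy theory, and a general $S_Q$ is a composite of them. Put
$$\bW=(\bZ/2)[\bZ]\,\big/\,(\bZ/2)[0]\cong\bigoplus_{j\in\bZ\setminus\{0\}}\bZ/2.$$

\begin{theorem}[\cite{HW73}]\label{thm: HW}
For all $m\geq5$ there are surjective homomorphisms
$$\Theta:P(S^1\times\bR^{m-1})\to\bW$$
such that $\Theta\circ S_Q=\Theta$ for every nondegenerate quadratic form $Q$.
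\end{theorem}

Here $\Theta$ is the second obstruction to pseudo-isotopy, in the case $\pi_1=\bZ$ and $\pi_2=0$. It is defined on the whole group because $\mathrm{Wh}_2(\bZ)=0$. Igusa's correction \cite{Ig84} to the theory concerns the first Postnikov invariant, which vanishes here. A suspension changes the obstruction at most by a sign, which is invisible in $\bW$. For $m\geq9$ the injectivity of $S_Q$, which is what separates our examples, also follows from the stability theorem \cite{Ig88}.

\end{document}
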